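\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fq}{\mathfrak{q}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Stk}{Stk}
\DeclareMathOperator{\Eu}{Eu}

\newtheoremstyle{scthm}{}{}{\itshape}{}{\scshape}{.}{ }{}
\newtheoremstyle{scdef}{}{}{}{}{\scshape}{.}{ }{}

\theoremstyle{scthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

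\theoremstyle{scdef}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

\title[The dimension filtration is not separated]{The dimension filtration on the localized Grothendieck ring of varieties is not separated}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, over any field of characteristic zero, $\LL-1$ is a zero divisor in the Grothendieck ring of varieties, and remains one after $\LL$ is inverted. Consequently the localized Grothendieck ring injects neither into its completion nor into the Grothendieck ring of stacks. An element of both kernels is the difference of two explicit threefolds. The proof combines two decompositions of a torsor associated with a Ch\^atelet surface and Iritani's blowup formula for quantum cohomology.
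\end{abstract}

\maketitle

The Grothendieck ring of varieties $K_0(\Var_k)$ over a field of characteristic zero is known to have zero divisors \cite{poonen}. The class $\LL$ of the affine line is one of them \cite{borisov}, so information is lost in passing to the localization $\cM_k=K_0(\Var_k)[\LL^{-1}]$.

Most applications require a further step. Motivic integrals take values in the completion $\hat\cM_k$ of $\cM_k$ with respect to the dimension filtration, and computations with moduli stacks take place in the ring $K_0(\Stk_k)$, which is obtained from $\cM_k$ by inverting $\LL^n-1$ for all $n\geq 1$ \cite{ekedahl}. An identity proved by either method would hold in $\cM_k$ if the maps
\[
 \cM_k\to K_0(\Stk_k) \qquad\text{and}\qquad \cM_k\to\hat\cM_k
\]
were injective. For the second map, the question goes back to the beginnings of motivic integration; see Denef and Loeser \cite[\S3]{dl}, and also \cite[Chapter~2]{cns}. Here we show that neither map is injective.

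The closest earlier results concern classes annihilated by powers of $\LL$. Borisov's identity has the form $(\LL^2-1)(\LL-1)\LL^7\,([Y]-[Y'])=0$, for two Calabi--Yau threefolds, but Martin showed that the factor $\LL^6$ already suffices \cite{martin}. These classes, like those studied later by Kuznetsov and Shinder \cite{ks}, vanish in $\cM_k$. Our example comes instead from the stably rational threefolds of Beauville, Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer \cite{bctss}.

\medskip

All fields in this note have characteristic zero, and a variety is a reduced separated scheme of finite type over a field. The \emph{dimension filtration} on $\cM_k$ is given by the subgroups $F^m$ generated by the classes $[Y]\,\LL^{-i}$ with $\dim Y-i\leq -m$. Thus the kernel of $\cM_k\to\hat\cM_k$ is $\bigcap_m F^m$.

\medskip

Consider the following cubic polynomial in $x$, and its discriminant:
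\begin{equation}\label{e.example}
 P=x^3+x+t^6, \qquad \delta=-4-27t^{12}.
\end{equation}
In the open subset $\{\delta P\neq 0\}$ of $\A^4$, with coordinates $t,x,y,z$, define two threefolds
\[
 V=\{y^2-\delta z^2=P\} \qquad\text{and}\qquad V'=\{y^2-\delta z^2=1\}.
\]

\begin{theorem}\label{t.main}
Let $k$ be a field of characteristic zero, and let $\alpha=[V]-[V']$ in $K_0(\Var_k)$. Then
\[
 (\LL-1)^2\,\alpha=0.
\]
On the other hand, $g(\LL)\,\alpha\neq 0$ for every polynomial $g$ with integer coefficients such that $g(1)\neq 0$.
\end{theorem}

In particular, $\alpha$ has infinite order in $\cM_k$. Either $\alpha$ or $(\LL-1)\alpha$ is then a nonzero element annihilated by $\LL-1$. Moreover, for every $n\geq 0$ we have
\[
 \alpha=(2\LL^{-1}-\LL^{-2})^n\,\alpha\ \in\ F^{n-3}.
\]
This proves the following.

\begin{corollary}\label{c.main}
The class $\LL-1$ is a zero divisor in $K_0(\Var_k)$ and in $\cM_k$. The maps $\cM_k\to\hat\cM_k$ and $\cM_k\to K_0(\Stk_k)$ are not injective, and their kernels contain an element of infinite order.
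\end{corollary}

The lost information can be seen on nonsingular projective varieties.

\begin{theorem}\label{t.projective}
There are nonsingular complex projective threefolds $X_1$ and $X_2$, with $X_1$ irrational and $X_2$ rational, such that $[X_1]-[X_2]=\alpha$. Their classes are therefore distinct in $\cM_\C$, but equal in $\hat\cM_\C$ and in $K_0(\Stk_\C)$.
\end{theorem}

The two halves of Theorem~\ref{t.main} are proved by different methods. The identity is elementary, and holds for the Ch\^atelet surface attached to any separable cubic. We obtain it by computing the class of one fourfold in two ways. This fourfold, and the tori that act on it, come from the proof of stable rationality in \cite{bctss} and its refinement by Shepherd-Barron \cite{sb}. Those arguments are birational, whereas we need to account for every stratum.

For the nonvanishing, we use Iritani's description of the quantum cohomology of a blowup \cite{iritani}. The idea of extracting additive invariants from the spectrum of the Euler vector field is due to Katzarkov, Kontsevich, Pantev, and Yu \cite{kkpy}, and our invariant is a numerical version of their atoms. We do not have to compute any Gromov--Witten invariants. The invariant counts certain eigenvalues, and if it vanished on $\alpha$, then the count for a compactification of $V$ would be $-1$.

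%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tori attached to a cubic}\label{sec:tori}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the following standard consequences of spreading out and noetherian induction; see \cite[Chapter~2]{cns}. A class in the Grothendieck ring of varieties over a base variety $S$ is zero if its restriction to each point $s\in S$ is zero. In particular, if every fiber $Y_s$ of a morphism $Y\to S$ is isomorphic to $Z_{\kappa(s)}$, for a fixed variety $Z$, then $[Y]=[Z][S]$. Also, a morphism which is bijective on geometric points induces an equality of classes.

In this section and the next, $P=x^3+px+q$ is any cubic over $k$ with discriminant $\delta\neq 0$. Set
\[
 K=k[s]/(s^2-\delta) \qquad\text{and}\qquad E=k[\theta]/(P(\theta)).
\]
Let $\Sigma=\Spec K$ and $\Theta=\Spec E\subset\A^1$, and write
\[
 d=[\Sigma] \qquad\text{and}\qquad e=[\Theta].
\]
The Galois action on the roots of $P$ turns each finite $S_3$-set into a finite \'etale $k$-scheme. This defines a homomorphism from the Burnside ring of $S_3$ to $K_0(\Var_k)$, under which the transitive sets with two and three elements go to $d$ and $e$. For instance, we have
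\[
 d^2=2d,\qquad e^2=e+de,\qquad de^2=3de.
\]
An element of the Burnside ring is determined by its numbers of fixed points under the subgroups of orders $1$, $2$, $3$, and $6$. Hence, to prove a polynomial identity in $\LL$, $d$, and $e$, it suffices to check it with $\LL$ an indeterminate and with
\begin{equation}\label{e.marks}
 (d,e)=(2,3),\quad (0,1),\quad (2,0),\quad (0,0).
\end{equation}

Write $\eta\mapsto\bar\eta$ for the involution of $K$, and $N$ and $\Tr$ for its norm and trace. We use the same notation after any base change, and we regard $K$ as an affine plane, with $N(y+sz)=y^2-\delta z^2$. Let $T$ be the torus $\{N=1\}$. It is the complement of $\Sigma$ in a conic $\overline T\cong\P^1$, and it acts on $\overline T$ as the group of automorphisms fixing $\Sigma$ pointwise. We have
\begin{equation}\label{e.basic}
\begin{gathered}{}
 [T]=\LL+1-d,\\
 [\{N=0\}]=1+(\LL-1)d,\qquad [\{N\neq 0\}]=(\LL-1)[T].
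\end{gathered}
\end{equation}

Let $\tilde T=\Map(\Theta,T)$ be the Weil restriction of $T_E$, that is, the torus of elements $u\in K\otimes E$ with $N(u)=1$. It contains $T$ as the subgroup of constant maps. Let $T'=\tilde T/T$.

\begin{lemma}\label{l.lift}
For every field extension $\kappa/k$, the map $\tilde T(\kappa)\to T'(\kappa)$ is surjective.
\end{lemma}

\begin{proof}
The cokernel is the kernel of $H^1(\kappa,T)\to H^1(\kappa,\tilde T)$. It is killed by $2$, because $T$ is split by $K$. It is also killed by $3$, because the composition of $T\to\tilde T$ with the product map $\tilde T\to T$ is $\lambda\mapsto\lambda^3$.
\end{proof}

\begin{lemma}\label{l.torus}
We have $[T']=\LL^2-\LL+1+\LL d+(\LL-2)e-(\LL-1)de$.
\end{lemma}

\begin{proof}
Decompose $T'$ according to the number of distinct values of a representative $u\colon\Theta\to T$. The constant maps contribute one point. A map with two values is determined, up to translation, by the root at which it takes the unrepeated value, together with the ratio of the two values. These maps contribute $e([T]-1)=e(\LL-d)$.

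Now suppose $u$ is injective. There is a unique isomorphism $g\colon\overline T\to\P^1$ such that $g\circ u$ is the inclusion of $\Theta$, and $g$ restricts to an embedding $\Sigma\to\P^1\setminus\Theta$. On geometric points every embedding arises in this way, and two maps $u$ give the same embedding exactly when they differ by an element of $T$. So the injective maps contribute
\[
 [\Map(\Sigma,\P^1\setminus\Theta)]-(\LL+1-e).
\]

For a closed subvariety $Z$ of a quasi-projective variety $Y$, sorting maps by the preimage of $Z$ gives
\[
 [\Map(\Sigma,Y)]=[\Map(\Sigma,Y\setminus Z)]+d\,[Z]\,[Y\setminus Z]+[\Map(\Sigma,Z)].
\]
Taking $Z$ to be a point of $\P^1$, we find $[\Map(\Sigma,\P^1)]=\LL^2+\LL d+1$. Also $[\Map(\Sigma,\Theta)]=3e$, because each of the nine maps has a stabilizer of order two in $S_3$. Taking $Z=\Theta$ and using $de^2=3de$, we obtain
\[
 [\Map(\Sigma,\P^1\setminus\Theta)]=\LL^2+\LL d+1-(\LL-2)de-3e.
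\]
The three contributions add up to the stated formula.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An identity for Ch\^atelet surfaces}\label{sec:chatelet}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $B=\A^1\setminus\Theta$, and consider the two $T$-torsors over $B$ given by
\[
 V_P=\{(x,\eta)\in B\times K : N(\eta)=P(x)\} \qquad\text{and}\qquad V'_P=B\times T.
\]
Set $\alpha_P=[V_P]-[V'_P]$, and note that
\begin{equation}\label{e.trivial}
 [V'_P]=(\LL-e)(\LL+1-d).
\end{equation}

\begin{lemma}\label{l.killed}
We have $d\,\alpha_P=e\,\alpha_P=0$.
\end{lemma}

\begin{proof}
Over $K$ the norm form is split, and both surfaces become $B\times\G_m$. So $d\,\alpha_P=0$.

Next work over $E$, where $P(x)=(x-\theta)P_1(x)$. The discriminant of $P_1$ is $\delta/P_1(\theta)^2$. Hence $E[x]/(P_1)\cong K\otimes E$, and $P_1(x)=N(x-\theta')$ for some $\theta'\in K\otimes E$. Dividing $\eta$ by $x-\theta'$ changes the equation of $V_P$ to $N(\eta)=x-\theta$, and we can eliminate $x$. This identifies $V_P$ with the complement in $\{N\neq 0\}$ of the locus $P_1(\theta+N(\eta))=0$. That locus is a $T$-torsor over $\Spec (K\otimes E)$, where $T$ is split, so its class is $d\,[T]$. By \eqref{e.basic}, the class of $V_P$ over $E$ is $(\LL-1-d)[T]$. This is also the class of $V'_P$ over $E$, so $e\,\alpha_P=0$.
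\end{proof}

Now consider the fourfold
\[
 W=\{(x,u)\in\A^1\times(K\otimes E) : N(u)=x-\theta\}.
\]
We first compute its class by projecting to the $x$-line.

\begin{lemma}\label{l.first}
We have $[W]=[T']\,[V_P]+(\LL-1)\bigl(1+(\LL-1)d\bigr)\,e\,[T]$.
\end{lemma}

\begin{proof}
The part $W^\circ$ of $W$ lying over $B$ is a $\tilde T$-torsor. We claim that it is induced from the $T$-torsor $V_P$. Over an algebraic closure, choose a square root of $\delta$, and index the roots $\theta_i$ of $P$ by $i\in\Z/3$. Then $\eta$ has components $\eta_\pm$ and $u$ has components $u_{i,\pm}$, and the equations of $V_P$ and $W$ are
\[
 \eta_+\eta_-=\prod_i(x-\theta_i) \qquad\text{and}\qquad u_{i,+}u_{i,-}=x-\theta_i.
\]
The formulas
\[
 u_{i,+}=\frac{\eta_+}{x-\theta_{i+1}},\qquad u_{i,-}=\frac{\eta_-}{x-\theta_{i-1}}
\]
define a $T$-equivariant morphism $\sigma\colon V_P\to W^\circ$ over $B$. An even permutation of the roots preserves both their cyclic order and the signs $\pm$, and an odd permutation reverses both. Hence $\sigma$ is defined over $k$, and $W^\circ\cong V_P\times^T\tilde T$, as claimed.

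Consider the resulting morphism $W^\circ\to\tilde T/T=T'$. By Lemma~\ref{l.lift}, each point of $T'$, with residue field $\kappa$, lifts to some $g\in\tilde T(\kappa)$. The fiber over this point is $g\cdot\sigma(V_P)_\kappa\cong(V_P)_\kappa$. Thus $[W^\circ]=[T'][V_P]$.

The rest of $W$ lies over $\Theta$, so we may work over $E$ and put $x=\theta$. Write $E\otimes E=E\times E'$, where $E'=E[x]/(P_1)\cong K\otimes E$, and decompose $u$ accordingly. The first component of $u$ is any point of $\{N=0\}$. The second lies in $K\otimes E'\cong E'\times E'$ and has a prescribed invertible norm, so it amounts to a unit of $E'$, that is, to a point of $\{N\neq 0\}$. Now apply \eqref{e.basic}.
\end{proof}

The second computation uses the fact that the equations of $W$ are linear in two of the variables. A copy of $V_P$ appears again, this time in the locus where the linear system drops rank.

\begin{lemma}\label{l.second}
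We have $[W]=(\LL^2-1)(\LL^2-\LL)+\LL\,[V_P]+\LL(\LL-1)d$.
\end{lemma}

\begin{proof}
Write $u=a+b\theta+c\theta^2$, with $a,b,c\in K$, and expand $u\bar u$ using $\theta^3=-p\theta-q$. The constant coefficient determines $x$. Comparing the coefficients of $\theta^2$ and $\theta$ identifies $W$ with the subvariety of $K^3$ defined by
\begin{align*}
 \Tr(a\bar c)&=pN(c)-N(b),\\
 \Tr(a\bar b)&=p\Tr(b\bar c)+qN(c)-1.
\end{align*}
These equations are linear in $a$, and the trace pairing is nondegenerate. We divide $W$ into three pieces.

Where $b$ and $c$ are linearly independent vectors in the plane $K$, there is exactly one solution $a$. This piece is isomorphic to $GL_2$, whose class is $(\LL^2-1)(\LL^2-\LL)$.

Where $c\neq0$ and $b=\lambda c$ for a scalar $\lambda$, the first equation is $\Tr(a\bar c)=(p-\lambda^2)N(c)$. Substituting this in the second gives
\[
 P(\lambda)\,N(c)=1.
\]
The map $(\lambda,c)\mapsto(\lambda,P(\lambda)c)$ identifies the surface defined by this last equation with $V_P$, and $a$ varies in an affine line. This piece has class $\LL[V_P]$.

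Where $c=0$, the equations are $N(b)=0$ and $\Tr(a\bar b)=-1$. So $b$ is a nonzero point of $\{N=0\}$, and again $a$ varies in an affine line. This piece has class $\LL(\LL-1)d$.
\end{proof}

\begin{proposition}\label{p.identity}
For every separable cubic $P=x^3+px+q$ over $k$, we have $(\LL-1)^2\alpha_P=0$ in $K_0(\Var_k)$.
\end{proposition}

\begin{proof}
Lemmas~\ref{l.first} and \ref{l.second} show that $([T']-\LL)\,[V_P]$ is equal to
\begin{equation}\label{e.rhs}
 (\LL-1)\Bigl(\LL^3-\LL+\LL d-\bigl(1+(\LL-1)d\bigr)(\LL+1-d)\,e\Bigr).
\end{equation}
We claim that $([T']-\LL)\,[V'_P]$ is also equal to \eqref{e.rhs}. It is enough to make the four substitutions \eqref{e.marks}. By Lemma~\ref{l.torus} and \eqref{e.trivial}, they give the following values.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
 (d,e) & [T']-\LL & [V'_P] & \text{\eqref{e.rhs}}\\ \hline
 (2,3) & \LL^2-3\LL+1 & (\LL-1)(\LL-3) & (\LL-1)(\LL^3-6\LL^2+10\LL-3)\\
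 (0,1) & \LL^2-\LL-1 & (\LL-1)(\LL+1) & (\LL-1)(\LL^3-2\LL-1)\\
 (2,0) & \LL^2+1 & \LL(\LL-1) & (\LL-1)(\LL^3+\LL)\\
 (0,0) & (\LL-1)^2 & \LL(\LL+1) & (\LL-1)(\LL^3-\LL)
\end{array}
\]
In each row the last entry is the product of the two before it, which proves the claim. Hence $([T']-\LL)\,\alpha_P=0$. By Lemma~\ref{l.torus}, the class $[T']-\LL$ is congruent to $(\LL-1)^2$ modulo $d$ and $e$, and these annihilate $\alpha_P$ by Lemma~\ref{l.killed}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An additive invariant from quantum cohomology}\label{sec:quantum}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section the ground field is $\C$. We prove the following statement, which is a simple instance of the principle behind \cite{kkpy}. Since it needs no Hodge structures, we deduce it directly from Iritani's theorem.

\begin{proposition}\label{p.invariant}
For each integer $m\geq1$, there is a homomorphism of additive groups $\nu_m\colon K_0(\Var_\C)\to\Z$ with these properties:
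\begin{enumerate}
\item $\nu_m(\LL\gamma)=\nu_m(\gamma)$ for every class $\gamma$, and $\nu_m(1)=0$;
\item $\nu_m([Y])\geq0$ for every nonsingular projective variety $Y$; and
\item if $C$ is a nonsingular connected projective curve of genus $g$, then $\nu_m([C])$ is $1$ if $2g=m$, and is $0$ otherwise.
\end{enumerate}
\end{proposition}

Let $Y$ be a nonsingular connected projective variety. Cohomology has complex coefficients, and curve classes are taken in $H_2(Y,\Z)$ modulo torsion. Choose a homogeneous basis $\phi_i$ for the even cohomology, and write a general even class as
\[
 \tau=\sum\tau^i\phi_i=\tau_0+\tau_2+\tau',
\]
where the three terms have degrees $0$, $2$, and at least $4$. The big quantum product $\star_\tau$ is defined on all of $H^*(Y)$, with Novikov variables $Q^\beta$, and the \emph{Euler vector field} is
\[
 \Eu=c_1(Y)+\sum\bigl(1-\tfrac12\deg\phi_i\bigr)\tau^i\phi_i.
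\]

Let $S_Y$ be the ring of finite sums of homogeneous series $\sum_\beta f_\beta(\tau')\,\xi^\beta$. Here $\beta$ runs over effective curve classes, each $f_\beta$ is a polynomial, and the degrees are $\deg\xi^\beta=2c_1(Y)\cdot\beta$ and $\deg\tau^i=2-\deg\phi_i$. This ring is a domain, as one sees by taking the terms of least degree with respect to an ample class. By the string, divisor, and dimension axioms, we have
\[
 \Eu\star_\tau=\tau_0\cdot\mathrm{id}+U_Y,
\]
where $U_Y$ is a matrix over $S_Y$ and $\xi^\beta$ stands for $Q^\beta\exp(\tau_2\cdot\beta)$. Since $\tau$ is even, $U_Y$ preserves the odd cohomology.

\begin{definition}
Let $\nu_m(Y)$ be the number of distinct eigenvalues of $U_Y$ on $H^{\mathrm{odd}}(Y)$, in an algebraic closure of the fraction field of $S_Y$, whose algebraic multiplicity is exactly $m$. If $Y$ is disconnected, take the sum over its components.
\end{definition}

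Let $i\colon Z\hookrightarrow Y$ be a nonsingular connected subvariety of codimension $r\geq2$, with normal bundle $\mathcal N$. Let $\pi\colon\tilde Y\to Y$ be the blowup, with exceptional divisor $D$. Set $\Lambda=\C(\!(\fq^{-1/(r-1)})\!)$, where $\deg\fq=2(r-1)$, and express the Novikov variables of $\tilde Y$ and $Z$ in terms of those of $Y$ by
\[
 Q_{\tilde Y}^\beta=Q^{\pi_*\beta}\,\fq^{-D\cdot\beta} \qquad\text{and}\qquad Q_Z^\beta=Q^{i_*\beta}\,\fq^{-c_1(\mathcal N)\cdot\beta/(r-1)}.
\]

\begin{theorem}[{\cite[Theorem~1.1, Corollary~1.2, and Theorem~5.18]{iritani}}]\label{t.iritani}
There is an invertible formal change of variables
\[
 H^*(\tilde Y)\to H^*(Y)\oplus H^*(Z)^{\oplus(r-1)},\qquad \tilde\tau\mapsto(\tau,\varsigma^{(1)},\ldots,\varsigma^{(r-1)}),
\]
defined over $\Lambda[\![Q]\!]$ and respecting degree and parity, whose differential is an isomorphism of rings
\[
 \bigl(H^*(\tilde Y),\star_{\tilde\tau}\bigr)\cong\bigl(H^*(Y),\star_\tau\bigr)\oplus\bigoplus_{j=1}^{r-1}\bigl(H^*(Z),\star_{\varsigma^{(j)}}\bigr)
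\]
taking the Euler vector field to the sum of the Euler vector fields.
\end{theorem}

\begin{lemma}\label{l.blowup}
We have $\nu_m(\tilde Y)=\nu_m(Y)+(r-1)\,\nu_m(Z)$.
\end{lemma}

\begin{proof}
Set the odd coordinates of $\tilde\tau$ equal to zero, and work over the domain $R=\Lambda[\![Q]\!][\![\tilde\tau]\!]$. By Theorem~\ref{t.iritani}, the operator $\tilde\tau_0+U_{\tilde Y}$ on $H^{\mathrm{odd}}(\tilde Y)$ is conjugate to the direct sum of the $r$ operators
\begin{equation}\label{e.blocks}
 \tau_0+U_Y,\qquad \varsigma^{(1)}_0+U_Z,\quad\ldots,\quad\varsigma^{(r-1)}_0+U_Z
\end{equation}
on odd cohomology. The entries are regarded as elements of $R$ through substitution homomorphisms from $S_{\tilde Y}$, from $S_Y$, and from $r-1$ copies of $S_Z$. It suffices to show that these homomorphisms are injective, so that they preserve multiplicities of eigenvalues, and that no two of the operators \eqref{e.blocks} share an eigenvalue.

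The homomorphism from $S_{\tilde Y}$ is injective because $\beta$ is determined by $\pi_*\beta$ and $D\cdot\beta$. Next let $\varsigma=\varsigma^{(j)}$, and consider a nonzero element $\sum f_\beta\,\xi^\beta$ of $S_Z$. Filter $R$ by the degree of $Q$ with respect to an ample class on $Y$. Among the classes with $f_\beta\neq0$, finitely many have least degree, and the part of the image in that degree is the sum over those classes of
\[
 Q^{i_*\beta}\,\fq^{-c_1(\mathcal N)\cdot\beta/(r-1)}\,\bigl(\exp(\varsigma_2\cdot\beta)\,f_\beta(\varsigma')\bigr)\big|_{Q=0}.
\]
The change of variables is invertible, so the components of $\varsigma_2$ and $\varsigma'$ at $Q=0$ are, up to additive constants, independent formal coordinates over $\Lambda$. Exponentials of distinct linear forms in $\varsigma_2$ are linearly independent over the polynomials in $\varsigma'$. Hence the sum is nonzero. The same argument, with $i_*$ replaced by the identity, applies to $S_Y$.

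Finally, the components of $(\tau,\varsigma^{(1)},\ldots,\varsigma^{(r-1)})$ are, up to additive constants, coordinates on $R$ over $\Lambda[\![Q]\!]$. Consider the partial derivatives with respect to $\tau_0,\varsigma^{(1)}_0,\ldots,\varsigma^{(r-1)}_0$. They extend uniquely to an algebraic closure of the fraction field of $R$. They kill the entries of $U_Y$ and of each copy of $U_Z$, and therefore also kill the eigenvalues of these matrices. So each of the $r$ derivations takes the value $1$ on the eigenvalues of one operator in \eqref{e.blocks}, and the value $0$ on the eigenvalues of the others. The $r$ sets of eigenvalues are therefore disjoint.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.invariant}]
By Bittner's theorem \cite[Theorem~3.1]{bittner}, the additive group of $K_0(\Var_\C)$ is generated by the classes of nonsingular projective varieties, subject to $[\emptyset]=0$ and the blowup relations $[\tilde Y]-[D]=[Y]-[Z]$. Since $\nu_m$ is additive over components, and blowing up a divisor changes nothing, we need only consider connected $Y$ and $Z$ with $r\geq2$. In view of Lemma~\ref{l.blowup}, we must show that $\nu_m(D)=r\,\nu_m(Z)$.

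Blow up $Y\times\P^1$ along $Z\times\{0\}$, and then along the strict transform of $Z\times\P^1$, which is isomorphic to $Z\times\P^1$. The result is the blowup of the product of the two ideals, so it is also the blowup of $\tilde Y\times\P^1$ along $D\times\{0\}$. Applying Lemma~\ref{l.blowup} to both descriptions gives
\[
 r\,\nu_m(Z)+(r-1)\,\nu_m(Z\times\P^1)=(r-1)\,\nu_m(Z\times\P^1)+\nu_m(D).
\]
Thus $\nu_m$ defines a homomorphism on $K_0(\Var_\C)$.

For any nonsingular projective $Z$, blowing up $Z\times\P^2$ along $Z\times\{\mathrm{pt}\}$ increases its class by $\LL[Z]$, and increases $\nu_m$ by $\nu_m(Z)$. This proves (1), since a point has no odd cohomology. Property (2) holds by definition. Property (3) is clear for $\P^1$. On a curve of genus $g\geq1$ the quantum product is the cup product, so $U_C$ is zero on $H^1(C)$, and there is one eigenvalue, of multiplicity $2g$.
\end{proof}

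%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A nonsingular compactification}\label{sec:compactification}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We continue to work over $\C$, and return to the polynomials $P$ and $\delta$ of \eqref{e.example}. Let $S\to\P^1$ be the Hirzebruch surface obtained by adding a section $S_\infty$ at infinity to the total space of $\O(2)$, with base coordinate $t$ and fiber coordinate $x$. Write $\Phi$ for the class of a fiber. Near $t=\infty$, in the coordinates $t'=1/t$ and $x'=x/t^2$, the cubic becomes $x'^3+t'^4x'+1$. So $P$ defines a curve $C_3\subset S$ of class $3S_\infty+6\Phi$, disjoint from $S_\infty$, and $\delta$ defines a section of $\O(12)$ with twelve simple zeros, all in $\A^1$.

The curve $C_3$ is nonsingular because $\delta$ has simple zeros, and it is connected because $P$ is irreducible, by Eisenstein's criterion at the prime $x$. It is a triple cover of $\P^1$ with twelve simple branch points, so its monodromy group is $S_3$. Let $C_6$ be its Galois closure, and let $C_2$ be the double cover of $\P^1$ branched at the zeros of $\delta$. The Riemann--Hurwitz formula gives
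\begin{equation}\label{e.genus}
 g(C_3)=4,\qquad g(C_2)=5,\qquad g(C_6)=13.
\end{equation}

\begin{proposition}\label{p.model}
There is a nonsingular projective threefold $X$, birational to $V$ and containing a copy of $C_3$, such that
\[
 [X]\equiv\alpha+\LL\bigl([C_6]+[C_2]-[C_3]\bigr)
\]
modulo the additive subgroup $\Z[\LL]\subset K_0(\Var_\C)$.
\end{proposition}

The combination of curves in parentheses reflects the Galois action on the Picard group of the generic fiber of $X\to\P^1$. For rational surfaces over nonclosed fields, such virtual \'etale schemes were studied by Lin, Shinder, and Zimmermann \cite{lsz}. What matters here is the negative coefficient.

\begin{proof}
Let $M=2S_\infty+3\Phi$, and let $f$ be a section of $\O_S(2M)$ whose divisor is the nonsingular curve $C_3\sqcup S_\infty$. On the affine chart with coordinates $t$ and $x$, we may take $f=P$. Let $X_0\to S$ be the conic bundle
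\[
 y^2-\delta z^2-fw^2=0
\]
in the bundle of lines in $\O_S\oplus\O_S(-6\Phi)\oplus\O_S(-M)$.

At a singular point of $X_0$, we have
\[
 y=\delta z=fw=0 \qquad\text{and}\qquad z^2\,\mathrm d\delta+w^2\,\mathrm df=0.
\]
The divisors of $\delta$ and $f$ are nonsingular, so both $z$ and $w$ must be nonzero. Hence $\delta=f=0$, and the two divisors are tangent. This happens at the twelve ramification points of $C_3\to\P^1$, and there are two singular points over each of them. Near such a ramification point, use $\delta$ and a translate of $x$ as coordinates, and write
\[
 f=a\delta+bx^2+c_1\delta x+c_2\delta^2+\cdots,\qquad ab\neq0.
\]
Set $w=1$ and $z=z_0+\zeta$, where $z_0^2=-a$. The quadratic part of the equation of $X_0$ is
\[
 y^2-bx^2-\delta\,(2z_0\zeta+c_1x+c_2\delta),
\]
which is nondegenerate. So the singularities of $X_0$ are $24$ ordinary double points. Let $X$ be their blowup. It is nonsingular and projective, and $[X]\equiv[X_0]$ modulo $\Z[\LL]$, since the exceptional divisors are quadric surfaces. The locus $y=z=0$ over $C_3$ is a copy of $C_3$ which avoids the double points.

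Let $A=\A^1\setminus\{\delta=0\}$. The fibers of $X_0\to\P^1$ over points outside $A$ have classes in $\Z[\LL]$. Indeed, the fiber over $\infty$ is a conic bundle over $\P^1$ with a section and four reducible fibers. A fiber over a zero of $\delta$ is the union of a copy of $\P^1$, where $w=0$, and an $\A^1$-bundle over the curve $y^2=f$. This curve is rational, because $f$ has one double zero and two simple zeros on the corresponding fiber of $S$.

Write $C_i^\circ$ for the part of $C_i$ over $A$, so that $C_6^\circ=C_2^\circ\times_AC_3^\circ$. We divide the part of $X_0$ over $A$ into three pieces. The locus $w=0$ is a $\P^1$-bundle over $C_2^\circ$. The locus where $w\neq0$ and $f\neq0$ is $V$. The locus where $w\neq0$ and $f=0$ is a family of pairs of lines $y^2=\delta z^2$ over $C_3^\circ\sqcup A$, and by \eqref{e.basic} its class is
\[
 [C_3^\circ]+(\LL-1)[C_6^\circ]+[A]+(\LL-1)[C_2^\circ].
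\]
Adding these, and working modulo $\Z[\LL]$, we obtain
\[
 [X]\equiv[V]+2\LL[C_2]+[C_3]+(\LL-1)[C_6].
\]
On the other hand, applying \eqref{e.trivial} over the base $A$ gives
\[
 [V']\equiv-\LL[C_2]-(\LL+1)[C_3]+[C_6].
\]
Substituting $[V]=\alpha+[V']$ completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main theorems}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem~\ref{t.main}]
Regard $V$ and $V'$ as varieties over the curve $\{\delta\neq0\}\subset\A^1_k$. Over each point of this curve, their fibers are the surfaces $V_P$ and $V'_P$ for a separable cubic over the residue field. By Proposition~\ref{p.identity}, the relative class $(\LL-1)^2([V]-[V'])$ restricts to zero at every point, so it is zero. Forgetting the base gives $(\LL-1)^2\alpha=0$ in $K_0(\Var_k)$.

For the second assertion, first take $k=\C$. The homomorphism $\nu_8$ of Proposition~\ref{p.invariant} vanishes on $\Z[\LL]$. By \eqref{e.genus}, it takes the value $1$ on $\LL[C_3]$, and the value $0$ on $\LL[C_2]$ and $\LL[C_6]$. So Proposition~\ref{p.model} gives
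\[
 \nu_8(\alpha)=\nu_8([X])+1\geq1.
\]
It follows that $\nu_8(g(\LL)\alpha)=g(1)\,\nu_8(\alpha)$ is nonzero whenever $g(1)\neq0$.

Now let $k$ be any field of characteristic zero. The class $\alpha$ is defined over $\Q$. An equation $g(\LL)\alpha=0$ in $K_0(\Var_k)$ involves finitely many varieties and morphisms, so it would hold over a finitely generated subfield of $k$. Such a field embeds in $\C$, and base change reduces us to the case already treated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.projective}]
By \cite[Th\'eor\`eme~2]{bctss}, if $P\in\C[t][x]$ is an irreducible monic cubic whose discriminant $\delta$ is squarefree of degree at least five, then the threefold $y^2-\delta z^2=P$ is not rational. So the threefold $X$ of Proposition~\ref{p.model} is irrational. Let $X_1$ be its blowup along $C_3$, and let $X_2$ be the blowup of $\P^3$ along disjoint copies of $C_2$ and $C_6$. Then
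\[
 [X_1]-[X_2]=\alpha+h(\LL)
\]
for some integer polynomial $h$.

The virtual Poincar\'e polynomial of $\alpha$ is zero, because $(\LL-1)^2\alpha=0$. Hence the coefficient of $\LL^j$ in $h$ is $b_{2j}(X_1)-b_{2j}(X_2)$. Both threefolds are connected, so Poincar\'e duality shows that $h(\LL)=n(\LL+\LL^2)$ for some integer $n$. Blowing up a point of a nonsingular threefold adds $\LL+\LL^2$ to its class. After blowing up $|n|$ points on one of the two threefolds, we therefore have $[X_1]-[X_2]=\alpha$.
\end{proof}

\begin{remark}
The identity of Theorem~\ref{t.main} can also be written as $\alpha=\LL(2-\LL)\,\alpha$. Thus $\alpha$ is divisible by every power of $\LL$, and the $\LL$-adic filtration on $K_0(\Var_k)$ is not separated either. We do not know whether $(\LL-1)\alpha$ is zero. The invariants $\nu_m$ cannot decide this, since they vanish on all multiples of $\LL-1$.
\end{remark}

\end{document}
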